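\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Minimax Rates for Linear Forms of Principal Components\\ beyond the BBP Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X,X_1,\dots,X_n$ be i.i.d. centered random variables in a separable Hilbert space with covariance operator $\Sigma$. We assume only that the one-dimensional marginals of $X$ have bounded kurtosis. Let $\theta$ be the eigenvector of the largest eigenvalue of $\Sigma$, which is separated from the rest of the spectrum by a fixed gap. We study estimation of $|\ip{\theta}{u}|$ and $\ip{\theta}{u}^2$, for a given vector $u$, when the effective rank of $\Sigma$ is beyond the Baik--Ben Arous--P\'ech\'e (BBP) transition and $\theta$ itself cannot be recovered. These functionals can still be estimated, and we find the minimax rates. If the effective rank is proportional to $n$, the rates are $n^{-h/4+o(1)}$ and $n^{-h/2+o(1)}$, where $h\in(0,1)$ is a harmonic measure in a slit disc, given by a ratio of elliptic integrals. This holds for spiked models in the whole subcritical phase, and for arbitrary covariance operators once the bound on the trace exceeds an explicit multiple of $n$. For larger effective ranks we obtain the exact logarithmic asymptotics of the risk. In particular, consistent estimation is possible if and only if the effective rank is at most $n^{1+o(1)}$. The estimators can be computed in polynomial time.
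\end{abstract}

\section{Introduction}\label{sec:intro}

In principal component analysis one is often interested in a single loading of a principal component, or in its alignment with a direction suggested by prior knowledge. These are linear forms $\ip{\theta}{u}$ of an eigenvector $\theta$ of a covariance operator $\Sigma$. Koltchinskii and Lounici \cite{KL} developed a dimension-free theory of such forms for Gaussian data. Its complexity parameter is the effective rank $\mathbf r(\Sigma)=\tr(\Sigma)/\|\Sigma\|_\infty$, and it gives $\sqrt n$-consistent estimators when $\mathbf r(\Sigma)\le cn$ for a small constant $c$. Koltchinskii, L\"offler and Nickl \cite{KLN} obtained efficient estimators for $\mathbf r(\Sigma)=o(n)$, and raised the question of what happens when this condition fails. Later work on general smooth functionals, with or without Gaussian assumptions, stays within this range \cite{K25,CK,LLGL}.

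Random matrix theory describes the proportional regime. Suppose that $\Sigma=I_p+(\lambda-1)\,\theta\otimes\theta$, that the data are Gaussian, and that $p/n\to R^2$. There is a phase transition at $\lambda=1+R$ \cite{BBP,Paul}. For $\lambda>1+R$ the sample spectrum has an outlier, and linear forms of $\theta$ can be estimated from the corresponding eigenvector \cite{BKYY,BDWW}. The estimators of Mestre \cite{Mestre} for general spectra also require separation in the sample spectrum. For $\lambda<1+R$ there is no outlier and the top sample eigenvector is asymptotically orthogonal to $\theta$. In fact, if $\theta$ is drawn uniformly from the sphere, no estimator has a nontrivial correlation with it \cite{Miolane}.

We show that the transition is not the limit for linear forms of $\theta$, and we determine how well they can be estimated beyond it.

Let $\HH$ be a real separable Hilbert space, complexified when resolvents are used. We write $\|\cdot\|_\infty$ and $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms, and $\|\cdot\|_{L_p}$ for norms of random variables. The letters $c,C$ denote positive constants that do not depend on $n$ or on the distribution within the class considered. Let $X,X_1,\dots,X_n$ be i.i.d. and centered in $\HH$, with $\E\|X\|^2<\infty$ and $\Sigma=\E(X\otimes X)$. Let $\sigma_1\ge\sigma_2\ge\dots$ be the eigenvalues of $\Sigma$, and let $\theta$ be a unit eigenvector for $\sigma_1$.

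\begin{assumption}\label{as}
For a constant $\kappa\ge3$ and all $y\in\HH$, \ $\E\ip{X}{y}^4\le\kappa\ip{\Sigma y}{y}^2$.
\end{assumption}

Gaussian vectors satisfy this with $\kappa=3$. The number
\[
N:=3n/\kappa
\]
will act as the sample size. Throughout, $1<\lambda<\Lambda$ and a unit vector $u$ are fixed.

\begin{definition}
Let $E\subset[0,\lambda)$ be a compact interval. We call $\Sigma$ \emph{$E$-separated} if $\sigma_1\in[\lambda,\Lambda]$ is simple and the rest of the spectrum lies in $E$. For a class $\cS$ of such operators and $\ell=1,2$, put
\[
\cR_\ell(\cS):=\inf_T\sup\ \bigl\|T(X_1,\dots,X_n)-|\ip{\theta}{u}|^\ell\bigr\|_{L_2},
\]
where the supremum is over all distributions that satisfy Assumption \ref{as} and have covariance in $\cS$.
\end{definition}

The absolute value is needed because $\theta$ is defined up to sign. By polarization, an upper bound on $\cR_2$ applies to every bilinear form of the spectral projector $\theta\otimes\theta$.

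\medskip\noindent\textbf{Example: Bounded Effective Rank.} Let $\dim\HH=\infty$ and $E=[0,1]$. The class $\cS_1(r)$ consists of all $E$-separated operators with $\tr(\Sigma)\le r$. Since $\sigma_1\in[\lambda,\Lambda]$, the trace and the effective rank agree up to a constant factor.

\medskip\noindent\textbf{Example: Bounded Dimension.} Let $\HH=\R^r$ and $E=[0,1]$. The class $\cS_2(r)$ consists of all $E$-separated matrices.

\medskip\noindent\textbf{Example: Spiked Covariance Model.} Let $\HH=\R^r$ and $E=[1,b]$, where $1<b<\lambda$. The class $\cS_3(r)$ consists of the $E$-separated matrices with at most $\sqrt r$ eigenvalues different from $1$.

\medskip
Our main results are Theorems \ref{th:main} and \ref{th:large}. Suppose that $r/N\to R^2$ and $\Lambda<1+R$, so that the largest eigenvalue is subcritical. Assume also that $R\ge2$ for $\cS_1$ and $R>1$ for $\cS_2$. Then
\begin{equation}\label{eq:rates}
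\cR_1=n^{-h/4+o(1)},\qquad \cR_2=n^{-h/2+o(1)},
\end{equation}
where $h$ is the probability that planar Brownian motion started at $\lambda$ leaves the disc $\{|z-1|<R\}$ before it hits $E$. For $E=[0,1]$,
\begin{equation}\label{eq:h01}
h=\int_0^{\lambda-1}\frac{dt}{\sqrt{t(t+1)(t+R^2)}}\ \bigg/\int_0^{R}\frac{dt}{\sqrt{t(t+1)(t+R^2)}}.
\end{equation}
For instance, take $\kappa=3$ and $\lambda=2$, for which the transition is at $r=n$. The rate for $\ip{\theta}{u}^2$ is about $n^{-0.39}$ when $r=4n$, and about $n^{-0.24}$ when $r=100n$. If $r/n\to\infty$ and $r=n^{1+o(1)}$, then on $\cS_1(r)$
\begin{equation}\label{eq:g}
\cR_2=\exp\Bigl(-(g+o(1))\frac{\log n}{\log(r/n)}\Bigr),\qquad g:=\operatorname{arccosh}(2\lambda-1).
\end{equation}
Consistent estimation is impossible if $r\ge n^{1+\delta}$ for some $\delta>0$.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:prelim} collects the facts on harmonic measure and Wishart matrices that we use.
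\item In Section \ref{sec:var} we bound the variance of the unbiased estimator of $\ip{q(\Sigma)u}{u}$, where $q$ is a polynomial of degree $O(\log n)$. The bound requires only Assumption \ref{as}. Its constants have to be exact, because they enter the exponent $h$.
\item In Section \ref{sec:upper} we construct the estimators and bound their risk for an arbitrary spectrum.
\item In Section \ref{sec:lower} we prove the lower bounds. We use a prior on spiked matrices with $O(\log n)$ spikes whose posterior is, up to a negligible truncation, Gaussian. This reduces the problem to one of analytic continuation.
\item In Section \ref{sec:main} we state the minimax rates and apply the method to entrywise estimation of $\theta$ and to support recovery.
\end{itemize}

Several ingredients come from earlier work. Kong and Valiant \cite{KV17,KV18} used unbiased chain statistics and polynomial approximation to estimate spectra, and to estimate the explained variance in regression from a sublinear sample. The paper \cite{KV18} is the closest precedent for \eqref{eq:g}. Sums over self-avoiding walks of logarithmic length reach sharp recovery thresholds in \cite{HS,DHS}, for models with independent entries. The smallness of crossing terms is the theme of \cite{Boed,BBvH}. The duality between approximation and moment matching is used for minimax bounds in \cite{LNS,CL}, and it is combined with complex analysis in \cite{PSW}. Our prior was suggested by the integral representations of spiked likelihood ratios in \cite{OMH}. To our knowledge, the rates \eqref{eq:rates} and \eqref{eq:g} are new even for Gaussian data.

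\section{Preliminaries}\label{sec:prelim}

\subsection{Harmonic measure and polynomials}

The facts below are classical; see \cite{Ransford,Walsh}. Let $\cD\subset\mathbb C$ be a bounded convex domain, symmetric about the real axis, and let $E\subset\cD$ be a compact real interval. Let $h(z;\cD,E)$ be the harmonic function on $\cD\setminus E$ with boundary values $0$ on $E$ and $1$ on $\partial\cD$. There is a conformal map $\varphi$ of $\cD\setminus E$ onto an annulus $\{1<|\zeta|<e^L\}$ with $\log|\varphi|=Lh$. It can be chosen to commute with conjugation and to be positive and increasing on the real segment to the right of $E$.

The two-constants theorem states that, for a polynomial $f$ and $h=h(z;\cD,E)$,
\begin{equation}\label{eq:two}
|f(z)|\le\bigl(\max_E|f|\bigr)^{1-h}\bigl(\max_{\overline\cD}|f|\bigr)^h .
\end{equation}

Let $\cD=\{|t|<R\}$ and $E=[a_1,a_2]$. Put $Q(t)=(t-a_1)(t-a_2)(R^2-a_1t)(R^2-a_2t)$. The Schwarz--Christoffel integral $\int dt/\sqrt Q$ maps the upper half-plane onto a rectangle. It sends $E$ and its reflection in $\partial\cD$ to opposite sides and, by symmetry, the half circle to the midline between them. Hence
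\begin{equation}\label{eq:h}
h(s;\cD,E)=\int_{a_2}^s\frac{dt}{\sqrt{Q(t)}}\ \bigg/\int_{a_2}^R\frac{dt}{\sqrt{Q(t)}},\qquad a_2<s<R.
\end{equation}
This is continuous in $(s,R,a_1,a_2)$, and it gives \eqref{eq:h01} after the shift $t=z-1$.

We need two more facts. By Chebyshev's inequality for polynomials, if $f$ is real of degree at most $k$ and $s>a_2$, then
\begin{equation}\label{eq:cheb}
|f(s)|\le e^{kg'}\max_{[a_1,a_2]}|f|,\qquad g'=\operatorname{arccosh}\frac{2s-a_1-a_2}{a_2-a_1}.
\end{equation}
By the Bernstein--Walsh theorem, for a compact convex set $\mathcal K$ and an open set $O\supset\mathcal K$ there exist $C$ and $\vartheta<1$ with the following property. Every bounded holomorphic $f$ on $O$ is within $C\vartheta^k\sup_O|f|$ of a polynomial of degree at most $k$, uniformly on $\mathcal K$.

\subsection{Wishart matrices}

Let $Z$ be an $N\times p$ standard Gaussian matrix. By \cite{DS}, with probability at least $1-2e^{-t^2/2}$,
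\begin{equation}\label{eq:DS}
\text{all nonzero singular values of $Z$ lie in }\bigl[\,|\sqrt p-\sqrt N|-t,\ \sqrt p+\sqrt N+t\,\bigr].
\end{equation}
Suppose that $p/N\to\gamma\in(0,\infty)$, and put $\psi_\gamma(t)=(1+t)(1+\gamma/t)$. The function $\psi_\gamma$ maps $(0,\sqrt\gamma)$ onto $((1+\sqrt\gamma)^2,\infty)$, and it is negative on $(-\min(1,\gamma),0)$. The empirical spectral distribution of $Z^\top Z/N$ converges to the Marchenko--Pastur law \cite{MP}. For $t$ in either interval, the formula for its Stieltjes transform gives, in probability,
\begin{equation}\label{eq:MP}
\frac1N\tr\Bigl(\psi_\gamma(t)-\frac{Z^\top Z}N\Bigr)^{-1}\to\frac t{1+t},\qquad
\frac1N\tr\Bigl(\psi_\gamma(t)-\frac{ZZ^\top}N\Bigr)^{-1}\to\frac t{t+\gamma}.
\end{equation}
For $0<t<\sqrt\gamma$, the second limit is less than $1/(1+\sqrt\gamma)$.

\section{Variance Bounds for Unbiased Estimators of Quadratic Forms}\label{sec:var}

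Let $(n)_l=n(n-1)\cdots(n-l+1)$. Put $U_0=I$ and
\[
U_l:=\frac1{(n)_l}\sum_{i_1,\dots,i_l\ \rm distinct}(X_{i_1}\otimes X_{i_1})\cdots(X_{i_l}\otimes X_{i_l}).
\]
For a polynomial $q(z)=\sum_lq_lz^l$, the operator $U(q):=\sum_lq_lU_l$ is an unbiased estimator of $q(\Sigma)$. Its variance is controlled by the size of $q$ on a curve along which
\[
\rho(z):=\frac1N\sum_j\frac{\sigma_j^2}{|z-\sigma_j|^2}
\]
is at most $1$.

\begin{theorem}\label{th:var}
Let $A,d_0>0$ and $n\ge n_0(\kappa,\Lambda,A,d_0)$. Suppose that Assumption \ref{as} holds and $\|\Sigma\|_\infty\le\Lambda$. Let $\Gamma$ be a simple closed contour of length $|\Gamma|$ that surrounds the spectrum of $\Sigma$ and stays at distance at least $d\ge d_0$ from it. Suppose that $\rho\le1$ on $\Gamma$. Then every polynomial $q$ of degree $k\le A\log n$ satisfies
\[
\bigl\|\ip{U(q)u}{u}-\ip{q(\Sigma)u}{u}\bigr\|_{L_2}\le\frac{\sqrt\kappa\,\Lambda|\Gamma|}{d^2}\,\frac{k^{3/2}}{\sqrt n}\,\max_\Gamma|q|.
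\]
\end{theorem}

\begin{proof}
Let $W_i=X_i\otimes X_i-\Sigma$ and $G=(z-\Sigma)^{-1}$, and put
\[
V_j(z)=\frac1{(n)_j}\sum_{i_1,\dots,i_j\ \rm distinct}\ip{GW_{i_1}G\cdots GW_{i_j}Gu}{u}.
\]
Expand each factor of $U_l$ as $\Sigma+W_i$. By expanding the resolvents at infinity,
\[
\frac1{2\pi i}\oint_\Gamma z^lGW_1G\cdots W_jG\,dz=\sum_{l_0+\dots+l_j=l-j}\Sigma^{l_0}W_1\Sigma^{l_1}\cdots W_j\Sigma^{l_j},
\]
where the sum is empty for $j>l$. This gives the Hoeffding decomposition
\begin{equation}\label{eq:hoeff}
\ip{U(q)u}{u}-\ip{q(\Sigma)u}{u}=\sum_{j=1}^k\frac1{2\pi i}\oint_\Gamma q(z)V_j(z)\,dz .
\end{equation}
By Minkowski's inequality it is enough to prove that
\begin{equation}\label{eq:Vj}
\E|V_j(z)|^2\le\frac{6j\kappa\Lambda^2}{d^4n},\qquad z\in\Gamma,\quad 1\le j\le k.
\end{equation}

Assumption \ref{as} implies $\E\|X\|^4<\infty$. So we may project $X$ on finitely many eigenvectors of $\Sigma$ and pass to the limit in $L_2$. Thus assume that $\dim\HH<\infty$ and that $\Sigma$ is invertible. Put
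\[
\xi=\Sigma^{-1/2}X,\quad \omega=\xi\otimes\xi-I,\quad S=\Sigma G,\quad a=\Sigma^{1/2}Gu,\quad a'=\Sigma^{1/2}G^*u,
\]
and define $\xi_i,\omega_i$ from $X_i$ in the same way. The summands of $V_j$ have the form $\ip{\omega_1S\omega_2\cdots S\omega_ja}{a'}$. Let $D=SS^*$, $T=\tr(D)$ and $\delta=\|D\|_2$. Then
\begin{equation}\label{eq:sizes}
\kappa T/3=n\rho(z)\le n,\qquad\delta\le\Lambda\sqrt n/d,\qquad\|a\|^2,\ \|a'\|^2\le\Lambda/d^2 .
\end{equation}

We start with three consequences of Assumption \ref{as}. The second is the source of the constant $\kappa/3$. The third controls the terms in which two chains visit the same observations in different orders.

\begin{lemma}\label{lem:mom}
Let $y$ be a complex vector, $B$ a complex matrix, $M\succeq0$ a Hermitian matrix, $f$ a square integrable vector-valued function, and $\xi'$ an independent copy of $\xi$. Then
\begin{gather}
\|\ip{\xi}{y}\|_{L_4}\le\kappa^{1/4}\|y\|,\qquad\bigl\|\,\|B\xi\|\,\bigr\|_{L_4}\le\kappa^{1/4}\|B\|_2,\label{eq:m1}\\
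\|\ip{M\xi}{\xi}\|_{L_2}\le\sqrt{\kappa/3}\,\bigl(\tr(M)+\sqrt2\|M\|_2\bigr),\label{eq:m2}\\
\E\bigl|\ip{f(\xi')}{\xi}\ip{B\xi}{\xi'}\ip{f(\xi)}{\xi'}\bigr|\le\kappa\|B\|_2\,\E\|f(\xi)\|^2.\label{eq:m3}
\end{gather}
\end{lemma}

\begin{proof}
Both $|\ip{\xi}{y}|^2$ and $\|B\xi\|^2$ are sums of squares of real linear forms of $\xi$. So \eqref{eq:m1} follows from the triangle inequality in $L_2$.

In \eqref{eq:m2} we may replace $M$ by its real part. If $\zeta\sim\mathcal N(0,M)$ is independent of $\xi$, then
\[
3\E\ip{M\xi}{\xi}^2=\E\ip{\xi}{\zeta}^4\le\kappa\E\|\zeta\|^4=\kappa\bigl(\tr(M)^2+2\|M\|_2^2\bigr).
\]

The integrand in \eqref{eq:m3} vanishes unless $B\xi\ne0$ and $B^*\xi'\ne0$. By the Cauchy--Schwarz inequality on this event, its expectation is at most the geometric mean of
\[
\E|\ip{f(\xi')}{\xi}|^2|\ip{B\xi}{\xi'}|\frac{\|B\xi\|}{\|B^*\xi'\|}
\quad\text{and}\quad
\E|\ip{f(\xi)}{\xi'}|^2|\ip{B\xi}{\xi'}|\frac{\|B^*\xi'\|}{\|B\xi\|}.
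\]
In the first expression, condition on $\xi'$ and apply H\"older's inequality with exponents $2,4,4$. By \eqref{eq:m1}, the conditional expectation is at most $\kappa\|B\|_2\|f(\xi')\|^2$. The second expression is symmetric to the first.
\end{proof}

For $M\succeq0$ define $\cT M=\E\bigl[\ip{S^*MS\xi}{\xi}\,\xi\otimes\xi\bigr]$.

\begin{lemma}\label{lem:T}
Let $\tau=\kappa T/3+2\kappa\delta$. Then $\|\cT^lI\|_\infty\le3\tau^l$ for all $l\ge0$.
\end{lemma}

\begin{proof}
Put $\nu(M)=\tr(DM)+\sqrt2\,\delta\|M\|_\infty$. We have $\tr(S^*MS)=\tr(DM)$ and $\|S^*MS\|_2\le\delta\|M\|_\infty$. The Cauchy--Schwarz inequality, together with \eqref{eq:m1} and \eqref{eq:m2}, gives
\[
\|\cT M\|_\infty\le\kappa\tr(DM),\qquad
\tr(D\,\cT M)=\E\ip{S^*MS\xi}{\xi}\ip{D\xi}{\xi}\le\frac\kappa3(T+\sqrt2\,\delta)\,\nu(M).
\]
Hence $\nu(\cT M)\le\frac\kappa3(T+4\sqrt2\,\delta)\nu(M)\le\tau\nu(M)$. For $l\ge1$ it follows that
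\[
\|\cT^lI\|_\infty\le\kappa\,\nu(\cT^{l-1}I)\le\kappa\tau^{l-1}(T+\sqrt2\,\delta)\le3\tau^l.\qedhere
\]
\end{proof}

We now symmetrize the chain. Let $\eta_0=a$ and
\[
\eta_j=\sum_\pi S\omega_{\pi(1)}\cdots S\omega_{\pi(j)}a=\sum_{i=1}^jS\omega_i\,\eta_{j-1}^{(i)}.
\]
Here $\pi$ runs over the permutations of $\{1,\dots,j\}$, and $\eta_{j-1}^{(i)}$ is $\eta_{j-1}$ evaluated at $\xi_1,\dots,\xi_j$ with $\xi_i$ omitted. Put $Q_j(M)=\E\ip{M\eta_j}{\eta_j}/j!$, $t_j=Q_j(I)$ and $M'=S^*MS$.

Expand $Q_j(M)$ as a double sum over $i$ and $i'$. Since $\E[\omega M'\omega]=\cT M-M'\preceq\cT M$, the $j$ diagonal terms contribute at most $Q_{j-1}(\cT M)$. For the term $(i,i')=(1,2)$, condition on $\xi_3,\dots,\xi_j$ and let $f(x)=\eta_{j-1}(x,\xi_3,\dots,\xi_j)$. Then $\E f(\xi)=0$. Therefore $\omega_1$ and $\omega_2$ can be replaced by $\xi_1\otimes\xi_1$ and $\xi_2\otimes\xi_2$ in $\E\ip{M'\omega_1f(\xi_2)}{\omega_2f(\xi_1)}$. By \eqref{eq:m3}, this expectation is at most $\kappa\delta\|M\|_\infty\E\|f(\xi)\|^2$ in absolute value. There are $j(j-1)$ such terms, so
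\[
Q_j(M)\le Q_{j-1}(\cT M)+(j-1)\kappa\delta\|M\|_\infty t_{j-1}.
\]
Iterating from $M=I$ and using Lemma \ref{lem:T}, we obtain
\[
t_j\le y_j:=3\tau^jt_0+3\kappa\delta\sum_{i=1}^j(i-1)\tau^{j-i}t_{i-1}.
\]
Since $y_j=\tau y_{j-1}+3\kappa\delta(j-1)t_{j-1}\le(\tau+3\kappa\delta(j-1))y_{j-1}$, it follows that
\begin{equation}\label{eq:tj}
t_j\le3(\kappa T/3+3j\kappa\delta)^j\|a\|^2 .
\end{equation}

Finally, $(n)_jV_j$ is a sum of $\binom nj$ orthogonal copies of $H_j=\sum_{i=1}^j\ip{\omega_i\eta_{j-1}^{(i)}}{a'}$. By \eqref{eq:m1}, $\E|H_j|^2\le j^2\kappa\|a'\|^2(j-1)!\,t_{j-1}$. Using \eqref{eq:sizes} and \eqref{eq:tj}, we get
\[
\E|V_j|^2=\frac{\E|H_j|^2}{j!\,(n)_j}\le\frac{3j\kappa\Lambda^2}{d^4n}\Bigl(\frac{n+3k\kappa\Lambda\sqrt n/d}{n-k}\Bigr)^{j-1}.
\]
As $j\le k\le A\log n$, the last factor is at most $2$ for $n\ge n_0$. This proves \eqref{eq:Vj}.
\end{proof}

\section{Estimators and Upper Bounds}\label{sec:upper}

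Write $w=\ip{\theta}{u}^2$. If a polynomial $q$ is small on $E$ and large on $[\lambda,\Lambda]$, then $\ip{q(\Sigma)u}{u}$ is close to $wq(\sigma_1)$. The eigenvalue $\sigma_1$ is unknown, so we use two such statistics:
\[
m_0=\ip{U(q)u}{u},\qquad m_1=\ip{U(zq)u}{u}.
\]
Let $\hat\sigma$ be the point of $[\lambda,\Lambda]$ closest to $m_1/m_0$, with $\hat\sigma=\lambda$ if $m_0=0$. Define
\begin{equation}\label{eq:est}
\hat w:=m_0/q(\hat\sigma).
\end{equation}
We estimate $|\ip{\theta}{u}|$ by $\sqrt{\hat w_+}$. Since $(\sqrt{\hat w_+}-\sqrt w)^2\le|\hat w-w|$, it suffices to bound the error of $\hat w$.

\begin{lemma}\label{lem:det}
Suppose that $q\ge q_*>0$ and $|q'|\le Mq$ on $[\lambda,\Lambda]$. Put $e_i=m_i-w\sigma_1^iq(\sigma_1)$ for $i=0,1$. Then
\[
|\hat w-w|\le\bigl(|e_0|+M|e_1|+M\Lambda|e_0|\bigr)/q_* .
\]
\end{lemma}

\begin{proof}
We have $\hat w-w=e_0/q(\sigma_1)+m_0\bigl(1/q(\hat\sigma)-1/q(\sigma_1)\bigr)$. The function $1/q$ is $(M/q_*)$-Lipschitz on $[\lambda,\Lambda]$. Also $|m_0||\hat\sigma-\sigma_1|\le|m_1-\sigma_1m_0|=|e_1-\sigma_1e_0|$.
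\end{proof}

The next theorem applies to an arbitrary spectrum.

\begin{theorem}\label{th:up}
Let $\Gamma$ be a convex contour surrounding $E\cup[\lambda,\Lambda]$, and let $\cD\supset\Gamma$ be a bounded convex domain. Suppose that both are symmetric about the real axis and independent of $n$. Let $\cS$ be a class of $E$-separated operators for which $\rho\le1$ on $\Gamma$. Then, for $\ell=1,2$,
\[
\cR_\ell(\cS)\le n^{-\ell h/4+o(1)},\qquad h=h(\lambda;\cD,E).
\]
\end{theorem}

\begin{proof}
We use the analogue of Faber polynomials for the map $\varphi$ of Section \ref{sec:prelim}. Let $m=\lfloor\log n/(2L)\rfloor$. Then $|\varphi|^m\le\sqrt n$ everywhere, and $\varphi^m\ge cn^{h/2}$ on $[\lambda,\Lambda]$.

Let $\mathcal K$ be the compact set bounded by $\Gamma$. Let $C_{\rm out}$ be a level curve of $|\varphi|$ that surrounds $\mathcal K$. Fix $\epsilon>0$ with $1+\epsilon<\varphi(\lambda)$, and let $C_{\rm in}=\{|\varphi|=1+\epsilon\}$. Inside $C_{\rm out}$ define
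\[
f(z)=\frac1{2\pi i}\oint_{C_{\rm out}}\frac{\varphi(\zeta)^m}{\zeta-z}\,d\zeta .
\]
Then $|f|\le C\sqrt n$ on a fixed neighborhood of $\mathcal K$. For $z\in E$ we can move the contour to $C_{\rm in}$, which gives $|f(z)|\le C(1+\epsilon)^m$. For $z$ in a fixed complex neighborhood of $[\lambda,\Lambda]$, the same move crosses the pole $\zeta=z$, and gives $f(z)=\varphi(z)^m+O((1+\epsilon)^m)$.

By the Bernstein--Walsh theorem there is a polynomial $q$ of degree $O(\log n)$ with $|q-f|\le1$ on $\mathcal K$. By symmetry we may take its coefficients real. Thus
\[
\max_\Gamma|q|\le C\sqrt n,\qquad\max_E|q|\le C(1+\epsilon)^m .
\]
Moreover $q=\varphi^m+O((1+\epsilon)^m)$ near $[\lambda,\Lambda]$. By Cauchy's estimate for the derivative, Lemma \ref{lem:det} applies for large $n$, with $q_*=cn^{h/2}$ and $M=C\log n$.

The quantity $e_i$ is the sum of a stochastic error, which is bounded by Theorem \ref{th:var}, and of the contribution of the spectrum in $E$. So $\|e_i\|_{L_2}\le C(\log n)^{3/2}+C(1+\epsilon)^m$, and
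\[
\|\hat w-w\|_{L_2}\le n^{-h/2+\epsilon/(2L)+o(1)}.
\]
Since $\epsilon$ is arbitrarily small, the theorem follows.
\end{proof}

When $r$ is much larger than $n$, Chebyshev polynomials are enough.

\begin{theorem}\label{th:upcheb}
There is a constant $C=C(\kappa,\lambda,\Lambda)$ such that, if $r\ge n$ and an integer $k\ge1$ satisfies $(Cr/n)^k\le n$, then
\[
\cR_\ell(\cS_1(r))\le\bigl(Ck^{5/2}e^{-gk}\bigr)^{\ell/2},\qquad\ell=1,2,
\]
where $g$ is defined in \eqref{eq:g}.
\end{theorem}

\begin{proof}
Taking $C\ge e$, we have $k\le\log n$. The risk is at most $1$, so after enlarging $C$ we may assume that $n$ is large.

Let $q(z)=T_k(2z-1)$, where $T_k$ is the Chebyshev polynomial. Then $|q|\le1$ on $[0,1]$, and all zeros of $q$ lie there. So Lemma \ref{lem:det} applies with $q_*=e^{gk}/2$ and $M=k/(\lambda-1)$.

Let $\Gamma$ be the circle $|z|=R_0$, where $R_0=2\Lambda\sqrt{r/N}\ge2\Lambda$. Its distance from the spectrum is at least $R_0/2$, so $\rho\le4\Lambda r/(NR_0^2)\le1$ on $\Gamma$. Also $|q|\le(6R_0)^k\le\sqrt n$ on $\Gamma$ if $C$ is large. In Theorem \ref{th:var} we have $|\Gamma|/d^2\le8\pi/R_0$, which absorbs the additional factor $z$ in $m_1$. Hence $\|e_i\|_{L_2}\le1+Ck^{3/2}$, and Lemma \ref{lem:det} finishes the proof.
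\end{proof}

\begin{remark}
The estimators can be implemented in polynomial time by color coding \cite{AYZ}, as in \cite{HS,DHS}. Color the observations independently and uniformly with $l$ colors. In $\ip{U_lu}{u}$, keep only the tuples with $l$ different colors, and multiply by $l^l/l!$. Dynamic programming over sets of colors computes this statistic from the inner products in $2^ln^{O(1)}$ operations. Its mean over the coloring is $\ip{U_lu}{u}$.

Given the coloring, it is a weighted $U$-statistic with weights in $[0,e^l]$. By orthogonality of the Hoeffding components, its second moment is at most $e^{2l}\E\ip{U_lu}{u}^2$. For the polynomials used above, $l=O(\log n)$. The coefficients $q_l$ are $n^{O(1)}$, and so are these moments, by Theorem \ref{th:var} on a large circle. An average over $n^{O(1)}$ colorings therefore changes $m_0$ and $m_1$ by $O(1)$ in $L_2$, which does not affect the bounds.
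\end{remark}

\section{Minimax Lower Bounds}\label{sec:lower}

In this section and the next, $r=r_n$. For $R>\Lambda-1$ with $E\subset\{|z-1|<R\}$, write
\[
h_R=h(\lambda;\{|z-1|<R\},E).
\]

\begin{theorem}\label{th:low}
Let $\ell\in\{1,2\}$.

(i) Suppose that $r/N\to R^2$ and $\Lambda<1+R$. Let $\cS$ be one of the classes $\cS_1(r)$, $\cS_2(r)$, $\cS_3(r)$, and in the first two cases assume that $R>1$. Then $\cR_\ell(\cS)\ge n^{-\ell h_R/4+o(1)}$.

(ii) Suppose that $r/n\to\infty$, and let $k=\lceil\log n/\log(r/(16\Lambda^2n))\rceil$. For every $\epsilon>0$ there is $c>0$ such that $\cR_\ell(\cS_1(r))\ge ce^{-\ell(g+\epsilon)k/2}$ for large $n$.

If $\kappa=3$, these bounds already hold for the subclass of Gaussian distributions.
\end{theorem}

\begin{proof}
We first reduce to Gaussian data. Let $X'\sim\mathcal N(0,\Sigma)$, and let $\chi$ be an independent Bernoulli variable with mean $3/\kappa$. Then $\sqrt{\kappa/3}\,\chi X'$ has covariance $\Sigma$ and satisfies Assumption \ref{as}. Outside an event of probability $o(1)$ that does not depend on $\Sigma$, a sample of size $n$ from this law can be generated from $\lceil3n/\kappa+n^{2/3}\rceil$ copies of $X'$. In the rest of the proof $N$ denotes this integer, and we observe $N$ Gaussian vectors.

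Let $p=\lfloor r-\Lambda\rfloor$ for $\cS_1$, and $p=r-1$ for the other classes. Identify $\R^p$ with a subspace orthogonal to $u$. All covariances below are supported on $\R u\oplus\R^p$. Put $\gamma_n=p/N$ and $\psi=\psi_{\gamma_n}$. In case (i), $\gamma_n\to R^2$. In case (ii), $\gamma_n\to\infty$.

Fix $s\in(\lambda-1,\Lambda-1)$, a point $v$ in the interior of $E$, and a compact interval $E'$ in the interior of $E-1$. Note that $0\notin E'$, and that $E'$ lies to the left of $0$ only for the classes $\cS_1$ and $\cS_2$. In case (i), also fix $R_1<R$ such that $E'\cup\{s\}\subset(-R_1,R_1)$. Define
\[
w_*=n^{-h'/2}\ \text{ in case (i)},\qquad w_*=e^{-g'k}\ \text{ in case (ii)},
\]
where $h'=h(s;\{|t|<R_1\},E')$ and $g'$ is the constant in \eqref{eq:cheb} for $E'$ and $s$. In both cases $n^{-1/2}\le w_*\le1$ for large $n$. We will prove that
\begin{equation}\label{eq:goal}
\cR_\ell\ge cw_*^{\ell/2}.
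\end{equation}
Letting $s\downarrow\lambda-1$, $E'\uparrow E-1$ and $R_1\uparrow R$ then proves the theorem, because $h'\to h_R$ by \eqref{eq:h}, and $g'\to g$.

\medskip\noindent\emph{Step 1: a signed measure.} For $\delta>0$, let $J_\delta$ consist of $0$ and of all $x\ge0$ with
\[
|\sqrt{\gamma_n}-1|-\delta\le\sqrt x\le\sqrt{\gamma_n}+1+\delta .
\]
For $x\in J_\delta$ put
\[
f_x(t)=\frac x{\psi(t)-x}=\frac{xt}{t^2-(x-1-\gamma_n)t+\gamma_n}.
\]

\begin{lemma}\label{lem:mu}
Let $\delta$ be small and $n$ large. There exist $K=O(\log n)$, points $t_0=s$ and $t_1,\dots,t_K\in E'$, and real numbers $\mu_0=w_*,\mu_1,\dots,\mu_K$ such that
\[
\sum_{a=1}^K|\mu_a|\le1,\qquad\sup_{x\in J_\delta}\Bigl|\sum_{a=0}^K\mu_af_x(t_a)\Bigr|\le Cn^{-1/2}.
\]
\end{lemma}

\begin{proof}
We have $f_0=0$. For nonzero $x\in J_\delta$, $|x-1-\gamma_n|\le(2+O(\delta))\sqrt{\gamma_n}$. So both roots of the denominator of $f_x$ have modulus at least $(1-O(\sqrt\delta))\sqrt{\gamma_n}$.

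In case (i), fix $R_2\in(R_1,R)$. For small $\delta$, the functions $f_x$ are holomorphic and uniformly bounded on $|t|\le R_2$. Hence their Taylor polynomials of some degree $k_1=O(\log n)$ approximate them within $n^{-1/2}$ on $|t|\le R_1$. By \eqref{eq:two}, every real polynomial $f$ satisfies
\[
w_*|f(s)|\le\max_{E'}|f|+n^{-1/2}\max_{|t|\le R_1}|f| .
\]
Apply the Hahn--Banach theorem on the space of real polynomials of degree at most $k_1$. It splits $f\mapsto w_*f(s)$ into two linear functionals, dominated by the two terms on the right. By Carath\'eodory's theorem, the first functional equals $f\mapsto-\sum_{a=1}^K\mu_af(t_a)$ with $K\le k_1+2$, $t_a\in E'$ and $\sum_{a\ge1}|\mu_a|\le1$. Therefore
\[
\Bigl|\sum_{a=0}^K\mu_af(t_a)\Bigr|\le n^{-1/2}\max_{|t|\le R_1}|f| .
\]
Apply this to the Taylor polynomials of $f_x$.

In case (ii), \eqref{eq:cheb} gives $w_*|f(s)|\le\max_{E'}|f|$ for degree at most $k$. The same argument yields $K\le k+2$ points and weights for which $\sum_{a=0}^K\mu_af(t_a)=0$ for all such $f$. On $|t|\le\sqrt{\gamma_n}/2$ we have $|f_x|\le C\sqrt{\gamma_n}$. So, on $|t|\le\Lambda$, the Taylor polynomial of $f_x$ of degree $k$ has error at most $C(2\Lambda/\sqrt{\gamma_n})^k$. This is at most $Cn^{-1/2}$ by the choice of $k$, since $\gamma_n\ge r/(4n)$ for large $n$.
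\end{proof}

\noindent\emph{Step 2: the priors.} Put $\varepsilon_a=\operatorname{sign}(t_a)$, $\alpha_a=|t_a|/(1+t_a)$ and $\psi_a=\psi(t_a)$. The numbers $\alpha_a$ are bounded away from $0$ and $\infty$, and $1-\varepsilon_a\alpha_a=1/(1+t_a)$. Decrease $\delta$ if necessary, so that for large $n$
\begin{equation}\label{eq:pos}
\varepsilon_a(\psi_a-x)\ge c\qquad\text{for all $a$ and all $x\in J_\delta$}.
\end{equation}
In case (i) this is possible by the properties of $\psi_\gamma$ in Section \ref{sec:prelim}, since $s<R$, and since negative $t_a$ occur only when $R>1$. In case (ii), $\psi_a/\gamma_n=1+1/t_a+o(1)$, while $x/\gamma_n$ equals $0$ or $1+o(1)$. So \eqref{eq:pos} holds there even with $c\gamma_n$ in place of $c$.

Let $\eta>0$ be a small constant, chosen last. Let $\cG$ be the set of all $B=(B_0,\dots,B_K)$, $B_a\in\R^p$, such that
\[
\bigl|\|B_a\|^2-\alpha_a\bigr|\le\eta,\qquad|\ip{B_a}{B_{a'}}|\le N^{-2/5}\quad(a\ne a').
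\]
For $B\in\cG$ define $\Sigma_B^{-1}=I_p-\sum_a\varepsilon_aB_a\otimes B_a$. For large $n$, the Gram matrix of $B$ is within $2\eta$ of $\operatorname{diag}(\alpha_a)$ in operator norm. Consequently $\Sigma_B$ is positive definite, and its eigenvalues on the span of $B$ are within $O(\sqrt\eta)$ of the numbers $1+t_a$. On the orthogonal complement it is the identity.

For an $N\times p$ matrix $Y$ put $\hat S=Y^\top Y/N$. Let $(B,Y)$ have joint density proportional to
\begin{equation}\label{eq:joint}
\mathbf 1_\cG(B)\exp\Bigl(-\frac12\|Y\|_2^2-\frac N2\sum_{a=0}^K\varepsilon_a\ip{(\psi_a-\hat S)B_a}{B_a}\Bigr).
\end{equation}
Given $B$, the rows of $Y$ are i.i.d. $\mathcal N(0,\Sigma_B)$. As $\cG$ is compact, \eqref{eq:joint} is integrable.

The matrix $Y$ contains the coordinates of the observations in $\R^p$. Under hypothesis $i\in\{0,1\}$, their coordinates along $u$ form the vector
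\[
y=Y\beta+\sqrt v\,\zeta,\qquad\beta=\sum_{a=0}^Kc_{a,i}B_a .
\]
Here $\zeta\sim\mathcal N(0,I_N)$ is independent of $(B,Y)$, and
\[
c_{a,1}=\sqrt{\eta\,(\varepsilon_a\mu_a)_+},\qquad c_{a,0}=\sqrt{\eta\,(\varepsilon_a\mu_a)_-}.
\]
Given $B$, the rows of $(y,Y)$ are i.i.d. centered Gaussian vectors whose covariance on $\R u\oplus\R^p$ is determined by
\begin{equation}\label{eq:prec}
\Sigma^{-1}=(0\oplus\Sigma_B^{-1})+v^{-1}(u-\beta)\otimes(u-\beta).
\end{equation}
So the marginal law of $B$ induces two priors on $\Sigma$. The law of $Y$ is the same under both.

\medskip\noindent\emph{Step 3: the two mixtures are close.} Call $Y$ \emph{regular} if the eigenvalues of $YY^\top/N$ lie in $J_\delta$ and
\begin{equation}\label{eq:reg}
\max_a\bigl|N^{-1}\tr|\psi_a-\hat S|^{-1}-\alpha_a\bigr|\le\eta/2 .
\end{equation}

\begin{lemma}\label{lem:reg}
Uniformly in $B\in\cG$, the conditional probability that $Y$ is regular tends to $1$.
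\end{lemma}

\begin{proof}
After a rotation of $\R^p$ we have $Y=(FD^{1/2},Z)$. Here $F$ and $Z$ are independent standard Gaussian matrices with $K+1$ and $p-K-1$ columns, and $D$ is the restriction of $\Sigma_B$ to the span of $B$.

For $\cS_1$ and $\cS_2$, we have $\liminf\gamma_n>1$ and $YY^\top\succeq ZZ^\top$. For $\cS_3$, we have $D\succeq I$, so the nonzero singular values of $Y$ dominate those of $(F,Z)$. In either case \eqref{eq:DS} gives the lower bound in the definition of $J_\delta$.

For the upper bound let $x=(\sqrt{\gamma_n}+1+\delta)^2$ and $M=(x-ZZ^\top/N)^{-1}$. By \eqref{eq:DS}, with probability tending to one, $M\succ0$ and $\|M\|_\infty\le C/\sqrt{\gamma_n}$. In that case $YY^\top/N\prec x$ if and only if $N^{-1}D^{1/2}F^\top MFD^{1/2}\prec I$. Given $Z$,
\[
\E\bigl\|N^{-1}F^\top MF-N^{-1}\tr(M)\,I\bigr\|_2^2\le2(K+1)^2\|M\|_\infty^2/N\to0 .
\]
In case (i), $N^{-1}\tr(M)\le1/(1+R)$ with probability tending to one, by \eqref{eq:MP}. Also $\|D\|_\infty\le\Lambda<1+R$ for small $\eta$. In case (ii), $\|M\|_\infty\to0$. This proves the upper bound.

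It remains to check \eqref{eq:reg}. In case (i), $\hat S$ differs from a standard Wishart matrix by a matrix of rank $O(\log n)$, so it has the same limiting spectral distribution. By \eqref{eq:pos}, the functions $x\mapsto|\psi_a-x|^{-1}$ are uniformly bounded and Lipschitz on $[0,\max J_\delta]$. So \eqref{eq:reg} follows from \eqref{eq:MP}. In case (ii), $\hat S$ has $p-N$ zero eigenvalues, and the normalized trace equals $(\gamma_n-1)/|\psi_a|+O(1/\gamma_n)=\alpha_a+o(1)$.
\end{proof}

Fix a regular $Y$. By \eqref{eq:pos} and \eqref{eq:joint}, the conditional law of $B$ given $Y$ is the law of independent vectors
\begin{equation}\label{eq:post}
B_a\sim\mathcal N\bigl(0,\ N^{-1}|\psi_a-\hat S|^{-1}\bigr),\qquad a=0,\dots,K,
\end{equation}
conditioned on $\cG$. These covariances have operator norm at most $C/N$, and their traces are within $\eta/2$ of $\alpha_a$. So, under \eqref{eq:post}, $\operatorname{Var}\|B_a\|^2\le C/N$, and $\E\ip{B_a}{B_{a'}}^2\le C/N$ for $a\neq a'$. By Chebyshev's inequality, the complement of $\cG$ has probability $O(K^2N^{-1/5})=o(1)$.

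We may therefore drop the conditioning on $\cG$, at a cost of $o(1)$ in total variation. Then $y$, given $Y$, is centered Gaussian with covariance $v_i(YY^\top/N)$, where
\[
v_i(x)=v+\sum_{a=0}^Kc_{a,i}^2\,\varepsilon_af_x(t_a)\ge v .
\]
By Lemma \ref{lem:mu},
\[
|v_1(x)-v_0(x)|=\eta\Bigl|\sum_a\mu_af_x(t_a)\Bigr|\le C\eta n^{-1/2},\qquad x\in J_\delta .
\]
The two covariances commute, so the Kullback--Leibler divergence between the two Gaussian laws is at most $CN\eta^2/n\le C\eta^2$. By Pinsker's inequality and Lemma \ref{lem:reg}, the two mixture laws of $(y,Y)$ are at total variation distance at most $C\eta+o(1)$. This is less than $1/4$ for small $\eta$ and large $n$.

\medskip\noindent\emph{Step 4: the functionals are separated.} Let $B\in\cG$, and write $c_a=c_{a,i}$. Then $\sum_ac_a^2\le2\eta$, so $\|\beta\|=O(\sqrt\eta)$. By \eqref{eq:prec}, $\Sigma$ is the identity on the orthogonal complement of the span of $u,B_0,\dots,B_K$ in $\R u\oplus\R^p$. On that span its eigenvalues are within $O(\sqrt\eta)$ of $v,1+t_0,\dots,1+t_K$. For small $\eta$, the operator $\Sigma$ is thus $E$-separated, with at most $K+2$ eigenvalues different from $1$ on $\R u\oplus\R^p$. For $\cS_1$ its trace is at most $p+\Lambda\le r$. So both priors are supported in the required class.

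Put $e=B_0/\|B_0\|$ and $\Delta=\sqrt K\,N^{-2/5}$. The definition of $\cG$ and \eqref{eq:prec} give
\[
\ip{\beta}{e}=c_0\|B_0\|+O(\Delta),\qquad\bigl\|\Sigma^{-1}e-(1-\|B_0\|^2)e\bigr\|\le C(c_0+\Delta).
\]
The number $1-\|B_0\|^2$ is within $\eta$ of $1/(1+s)$. It is therefore at distance at least $c$ from all eigenvalues of $\Sigma^{-1}$ other than $1/\sigma_1$. Hence $\|\theta-e\|\le C(c_0+\Delta)$ for a suitable sign of $\theta$. Taking the inner product of $\Sigma^{-1}\theta=\theta/\sigma_1$ with $u$, we find
\[
(1-v/\sigma_1)\ip{\theta}{u}=\ip{\beta}{\theta}=c_0\|B_0\|+O(\sqrt\eta\,c_0+\Delta).
\]
Under hypothesis $0$, $c_0=0$, and so $|\ip{\theta}{u}|\le C\Delta$. Under hypothesis $1$, $c_0=\sqrt{\eta w_*}\ge\sqrt\eta\,n^{-1/4}$, so that $\Delta=o(c_0)$. Hence $|\ip{\theta}{u}|\ge c\sqrt{\eta w_*}$ for small $\eta$.

The values of $|\ip{\theta}{u}|^\ell$ under the two priors are therefore separated by $cw_*^{\ell/2}$. By Step 3 and the initial reduction, the two mixtures of the original experiment are at total variation distance at most $1/2$. So every estimator errs by at least half of this separation, with probability at least $1/4$, for some distribution in the class. This proves \eqref{eq:goal}.
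\end{proof}

\section{Minimax Rates and Entrywise Bounds for the Principal Component}\label{sec:main}

We can now state the main results.

\begin{theorem}\label{th:main}
Suppose that $\kappa r/(3n)\to R^2\in(0,\infty)$ and $\Lambda<1+R$. Let $\cS$ be $\cS_1(r)$ with $R\ge2$, or $\cS_2(r)$ with $R>1$, or $\cS_3(r)$. Then
\[
\lim_{n\to\infty}\frac{\log\cR_1(\cS)}{\log n}=-\frac{h_R}4,\qquad
\lim_{n\to\infty}\frac{\log\cR_2(\cS)}{\log n}=-\frac{h_R}2 .
\]
The exponent $h_R\in(0,1)$ is given by \eqref{eq:h} with $s=\lambda-1$ and $[a_1,a_2]=E-1$. For $\kappa=3$ the limits are the same if only Gaussian distributions are allowed.
\end{theorem}

\begin{proof}
The lower bounds are Theorem \ref{th:low}(i). For the upper bounds take $R<R_1<R_2$, $\Gamma=\{|z-1|=R_1\}$ and $\cD=\{|z-1|<R_2\}$. The largest eigenvalue contributes $O(1/n)$ to $\rho$ on $\Gamma$. For $z\in\Gamma$ and $\sigma\in[0,1]$,
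\[
|z-\sigma|\ge R_1-1+\sigma\ge
\begin{cases}R_1\sqrt\sigma,&R_1\ge2,\\ R_1\sigma,&R_1\ge1.\end{cases}
\]
The first line for $\cS_1$, and the second for $\cS_2$, give $\rho\le r/(NR_1^2)+o(1)$ on $\Gamma$. The same bound holds for $\cS_3$, since the spikes contribute $O(\sqrt r/n)$. So $\rho\le1$ on $\Gamma$ for large $n$. Apply Theorem \ref{th:up} and let $R_2\downarrow R$.
\end{proof}

\begin{theorem}\label{th:large}
Let $\cS=\cS_1(r)$ and $\ell\in\{1,2\}$.

(i) If $r/n\to\infty$ and $\log(r/n)=o(\log n)$, then
\[
\log\frac1{\cR_\ell(\cS)}=(1+o(1))\,\frac\ell2\operatorname{arccosh}(2\lambda-1)\,\frac{\log n}{\log(r/n)}.
\]

(ii) For any sequence $r=r_n\ge\Lambda$, we have $\cR_\ell(\cS)\to0$ if and only if $\limsup_n\log r/\log n\le1$.
\end{theorem}

\begin{proof}
In (i), the largest integer $k$ allowed in Theorem \ref{th:upcheb} and the integer $k$ of Theorem \ref{th:low}(ii) both equal $(1+o(1))\log n/\log(r/n)$, which tends to infinity. The two bounds then match.

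In (ii), sufficiency follows from (i), because the risk is monotone in $r$. If $r\ge n^{1+\delta}$ along a subsequence, then $k$ in Theorem \ref{th:low}(ii) is bounded along it. So the risk is bounded away from zero along that subsequence.
\end{proof}

\begin{remark}
By Theorem \ref{th:upcheb} with $k$ fixed, any prescribed accuracy is reached with $n=O(r^{k/(k+1)})$ observations for a suitable $k$. This is sublinear in the effective rank. In contrast, the Gaussian sample covariance needs $n\gg\mathbf r(\Sigma)$ to be consistent in operator norm \cite{KL17}.
\end{remark}

\begin{remark}
As $\lambda$ approaches $1+R$ from below, $h_R\to1$. The exponent for $\ip{\theta}{u}^2$ then tends to the parametric value $1/2$, but the exponent for $|\ip{\theta}{u}|$ tends only to $1/4$.
\end{remark}

\begin{remark}
Some questions remain open. For $\cS_1$ with $R<2$, and for $\cS_2$ with $R\le1$, we obtain polynomial upper bounds but not the exact exponent. This gap is empty if $\lambda\ge3$ and $\lambda\ge2$, respectively, since $R>\lambda-1$. We also do not know whether Theorem \ref{th:up} is sharp for each fixed nonisotropic spectrum, and we have not identified the factors $n^{o(1)}$. Finally, the estimators use $E$, $\lambda$, $\Lambda$ and a bound on $r/N$.
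\end{remark}

Although $\theta$ cannot be recovered in the Hilbert norm, it can be recovered entrywise, with no sparsity assumption. Let $u_1,\dots,u_p$ be orthonormal, and put $\theta^{(j)}=\ip{\theta}{u_j}$.

\begin{corollary}\label{cor:sup}
Let $A\ge1$ be an integer, $p\le n^A$ and $n\le r\le n^{1+o(1)}$. There exist $c=c(\kappa,\lambda,\Lambda,A)>0$ and an estimator $\tilde\theta\in\R^p$ with the following property. For large $n$, under Assumption \ref{as} and for all $\Sigma\in\cS_1(r)$, with probability at least $1-1/n$,
\[
\min_\pm\max_{j\le p}|\tilde\theta^{(j)}\mp\theta^{(j)}|\le\beta_n:=\exp\Bigl(-\frac{c\log n}{\log(2r/n)}\Bigr).
\]
\end{corollary}

\begin{proof}
Split the sample into $b_0=10A+10$ blocks of size $n'=\lfloor n/b_0\rfloor$. On each block use the estimator from the proof of Theorem \ref{th:upcheb}, with the largest $k$ such that $(Cr/n')^{2k}\le n'$. Then $k\ge c\log n/\log(2r/n)$ and $k\to\infty$. Now $|q|\le(n')^{1/4}$ on $\Gamma$, so the stochastic parts of $e_0$ and $e_1$ have variance at most $n^{-2/5}$ for large $n$. By Lemma \ref{lem:det}, each block estimate has error at most $\epsilon_n=Cke^{-gk}$ with probability at least $1-2n^{-2/5}$. The median of the block estimates has a larger error with probability at most $4^{b_0}n^{-b_0/5}$.

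Apply this to the vectors $u_j$ and $(u_i\pm u_j)/\sqrt2$. By polarization and the union bound, all products $\theta^{(i)}\theta^{(j)}$ are estimated within $\epsilon_n$ with probability at least $1-1/n$. Let $\tilde\theta$ be a vector in the unit ball of $\R^p$ whose products $\tilde\theta^{(i)}\tilde\theta^{(j)}$ best fit these estimates in the maximum norm.

Put $x_j=\tilde\theta^{(j)}-\theta^{(j)}$ and $y_j=\tilde\theta^{(j)}+\theta^{(j)}$. Then $|x_iy_j+x_jy_i|\le4\epsilon_n$ for all $i,j$. Let $i$ maximize $|x_i|$ and $j$ maximize $|y_j|$. If $|y_i|\ge|y_j|/2$ or $|x_j|\ge|x_i|/2$, a diagonal entry gives $|x_iy_j|\le4\epsilon_n$. Otherwise the entry $(i,j)$ gives $|x_iy_j|\le16\epsilon_n/3$. So one of $x$ and $y$ has maximum norm at most $3\sqrt{\epsilon_n}$, which is at most $\beta_n$ for small $c$.
\end{proof}

\noindent\textbf{Example: Support Recovery beyond the Transition.} Let $\tilde J=\{j:|\tilde\theta^{(j)}|>\beta_n\}$. With probability at least $1-1/n$, the set $\tilde J$ contains every $j$ with $|\theta^{(j)}|>2\beta_n$, and no $j$ with $\theta^{(j)}=0$. If $r/n$ is bounded, however large the bound, $\beta_n$ is at most a negative power of $n$. The thresholding procedure of \cite{KL} has a smaller threshold, but it requires Gaussian data and an effective rank below a small multiple of $n$.

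\end{document}
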